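\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\mz}{\mathcal{Z}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sH}{\mathsf{H}}

\title[Modular forms and multiple zeta values of arbitrary depth]{Modular forms and upper bounds for\\ multiple zeta values of arbitrary depth}
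\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove upper bounds of Broadhurst--Kreimer type for multiple zeta values in every weight and depth. One of them takes into account all cusp forms of weight $k\not\equiv 2 \bmod 12$. Another takes into account more than $89$ percent of the cusp forms in every large weight. We also show that the full Broadhurst--Kreimer upper bound follows from the injectivity half of a conjecture of Tasaka.
\end{abstract}

\maketitle

\section{Introduction}

Gangl, Kaneko and Zagier showed in \cite{GKZ} that every cusp form for $\SL_2(\Z)$ produces a relation among the multiple zeta values
\[ \zeta(k_1,\dots,k_r)=\sum_{0<m_1<\dots<m_r}\frac{1}{m_1^{k_1}\cdots m_r^{k_r}}\,,\quad (k_1,\dots,k_{r-1}\geq 1,\ k_r\geq 2) \]
of depth $r=2$. In weight $k_1+k_2=12$ this is the relation
\begin{equation}\label{eq:gkz}
28\zeta(3,9)+150\zeta(5,7)+168\zeta(7,5)=\frac{5197}{691}\zeta(12)\,.
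\end{equation}
Bachmann \cite{Ba} found relations of the same shape for modified double zeta values, by lifting them to identities for Hecke eigenforms. In this note we study the effect of the cusp forms in higher depth.

Let $D_r\mz_k$ be the $\Q$-vector space spanned by the multiple zeta values of weight $k$ and depth at most $r$, where $1$ has weight and depth zero. Write $S_k$ for the space of cusp forms of weight $k$, and set
\[ \sE=\frac{x^2}{1-x^2}\,,\quad \sO=\frac{x^3}{1-x^2}\,,\quad \sS=\sum_k \dim S_k\, x^k=\frac{x^{12}}{(1-x^4)(1-x^6)}\,. \]
Broadhurst and Kreimer \cite{BK} conjectured that
\begin{equation}\label{eq:bk}
\sum_{k,r\geq 0}\dim D_r\mz_k\, x^ky^r \;\leq\; \frac{1}{1-y}\cdot\frac{1+\sE y}{1-\sO y+\sS y^2-\sS y^4}
\end{equation}
holds with equality. Inequalities between power series are meant coefficientwise. Equality is a transcendence statement, whereas the inequality asserts the existence of relations. It is known for $r\leq 3$ (\cite{GKZ,G,IO}). For $r\geq k$ the cusp forms cancel, and it is the theorem of Terasoma \cite{Te} and of Deligne and Goncharov \cite{DG}. For general $r$ one has to show that the consequences of the period polynomial relations in higher depth are independent of each other. This property was isolated as a conjecture by Carr, Gangl and Schneps \cite{CGS}, and as a Koszulity condition by Enriquez and Lochak \cite{EL}.

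We do not obtain \eqref{eq:bk} unconditionally. Our first result proves it, in all weights and depths, with $\sS$ replaced by a series which counts most of the cusp forms. Let $I$ be any set of odd integers $\geq 3$. Among the pairs of odd integers $3\leq a<b$ with $a+b=k$, let $\alpha_k$ be the number with both entries in $I$, and $\beta_k$ the number with exactly one entry in $I$. Put
\begin{equation}\label{eq:sk}
s_k=\min\big(\beta_k,\ \max(\dim S_k-\alpha_k,\,0)\big)\,,\qquad \sS_I=\sum_k s_kx^k\,.
\end{equation}

\begin{theorem}\label{thm:main1}
For every set $I$ of odd integers $\geq 3$ we have
\[ \sum_{k,r\geq 0}\dim D_r\mz_k\, x^ky^r \;\leq\; \frac{1}{1-y}\cdot\frac{1+\sE y}{1-\sO y+\sS_I y^2-\sS_I y^4}\,. \]
The same bound holds for motivic multiple zeta values.
\end{theorem}

The empty set gives the bound which ignores the cusp forms. Better choices give the following.

\begin{corollary}\label{cor:main1}
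In Theorem \ref{thm:main1} one can achieve either of the following.
\begin{enumerate}[i)]
\item We have $s_k=\dim S_k$ for all $k\not\equiv 2 \bmod 12$. More precisely,
\[ \sS_I=\sS-\frac{x^{26}}{(1-x^{12})^2}\,. \]
\item We have $s_k/\dim S_k\rightarrow 2\sqrt6-4=0.898\ldots$ as $k\rightarrow\infty$ through all even integers.
\end{enumerate}
\end{corollary}

Our second result concerns the full bound. To study totally odd multiple zeta values, Brown \cite{B2} and Tasaka \cite{T} introduced square matrices $C_{k,r}$ and $E_{k,r}$ built from binomial coefficients. Tasaka also constructed a map $T_{k,r}$ from period polynomials in $r$ variables to the kernel of $E_{k,r}$. We recall the definitions in Section \ref{sec:proofs}. The following three statements are expected to hold for all $k$ and $r$ (see \cite{B2,T,DMNW,Li}).
\begin{enumerate}
\item[(I)] The map $T_{k,r}$ is injective.
\item[(S)] The map $T_{k,r}$ is surjective onto $\ker E_{k,r}$.
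\item[(B)] The rank of $C_{k,r}$ is the coefficient of $x^ky^r$ in $(1-\sO y+\sS y^2)^{-1}$.
\end{enumerate}

\begin{theorem}\label{thm:main2}
\begin{enumerate}[i)]
\item Suppose there is an $r_0$ such that \textup{(I)} holds for all $k$ and all $r\geq r_0$. Then the Broadhurst--Kreimer bound \eqref{eq:bk} holds in all weights and depths, for real and for motivic multiple zeta values.
\item Any two of the statements \textup{(I)}, \textup{(S)} and \textup{(B)}, taken for all $k$ and $r$, imply the third.
\end{enumerate}
\end{theorem}

That (I) and (S) imply (B) was known (see \cite{Li}), and we include it for completeness.

In Section \ref{sec:depth} we reduce the upper bounds to the computation of the Hilbert series of a quadratic algebra. In Section \ref{sec:perpol} we show that a nonzero period polynomial has few vanishing coefficients. The main results are proved in Section \ref{sec:proofs}.

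\section{Multiple zeta values and a quadratic algebra}\label{sec:depth}

Let $V$ be the $\Q$-vector space with basis $\sigma_3,\sigma_5,\sigma_7,\dots$, and let $U$ be the free associative algebra on $V$. It is graded by the \emph{weight}, where $\sigma_a$ has weight $a$, and by the \emph{length} of words.

For even $k$ let $W_k$ be the space of homogeneous polynomials $P\in X^2Y^2\Q[X^2,Y^2]$ of degree $k-2$ which satisfy
\begin{equation}\label{eq:per}
\begin{split}
&P(X,Y)+P(Y,X)=0\,,\\
&P(X,Y)+P(Y-X,X)-P(Y-X,Y)=0\,.
\end{split}
\end{equation}
These are the restricted even period polynomials. We regard $W=\bigoplus_k W_k$ as a subspace of $V\otimes V\subset U$ by
\[ P=\sum_{a,b}p_{a,b}X^{a-1}Y^{b-1}\longmapsto \sum_{a,b}p_{a,b}\,\sigma_a\sigma_b=\sum_{a<b}p_{a,b}\,[\sigma_a,\sigma_b]\,. \]

Let $\mh=\bigoplus_k\mh_k$ be the algebra of motivic multiple zeta values, with its increasing depth filtration $D_r$ (see \cite{B1,B2}). We have $D_{-1}\mh=0$ and $D_0\mh=\mh_0=\Q$, and the period map sends $D_r\mh_k$ onto $D_r\mz_k$. It therefore suffices to bound $\dim D_r\mh_k$. All we need from the motivic theory is the following known result.

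\begin{theorem}[\cite{DG,B1,B2}]\label{thm:motivic}
There is an action of $U$ on $\mh$, in which $\sigma_a$ lowers the weight by $a$, with the following properties.
\begin{enumerate}[i)]
\item The elements annihilated by all $\sigma_a$ are the polynomials in $\zeta^{\mathfrak m}(2)$.
\item We have $V\cdot D_r\mh\subset D_{r-1}\mh$ and $W\cdot D_r\mh\subset D_{r-4}\mh$.
\end{enumerate}
\end{theorem}

\begin{proof}
The action is that of the motivic Lie algebra, which is free on the $\sigma_a$. Part i) follows from the description of $\mh$ as a comodule in \cite[Section 2]{B1}.

For ii) we use the results of \cite{B2}. The motivic Lie algebra maps to the free Lie algebra on $e_0,e_1$, equipped with the Ihara bracket. We normalize $\sigma_a$ so that its image is $\operatorname{ad}(e_0)^{a-1}e_1$ plus terms of higher degree in $e_1$. The action on $\mh$ is dual to the linearized Ihara action, which is homogeneous in $e_1$. Hence an element whose image has only terms of degree $\geq j$ in $e_1$ lowers the depth by $j$. For an element of $W$ the terms of degree two vanish. These are the relations of Ihara and Takao (see also \cite{S}). Its weight is even, so the terms of degree three vanish as well, by the parity theorem for the depth-graded motivic Lie algebra.
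\end{proof}

Let $R\subset W$ be a subspace which is graded by weight, and let $\sR=\sum_k\dim R_k\,x^k$. Put $A_R=U/(R)$, where $(R)$ is the two-sided ideal generated by $R$. We write $\sH_R(x,y)$ for the Hilbert series of $A_R$, with $x$ recording the weight and $y$ the length. The next lemma uses the same degrees as the special depth filtration of \cite{CGS}.

\begin{lemma}\label{lem:bound}
For every graded subspace $R\subset W$ we have
\[ \sum_{k,r\geq 0}\dim D_r\mh_k\,x^ky^r\;\leq\;\frac{1}{1-y}\cdot\frac{1+\sE y}{\sH_R^{-1}-\sR y^4}\,. \]
\end{lemma}

\begin{proof}
Choose a bigraded complement $B$ of $(R)$ in $U$. Then
\[ (R)=URU=BRU+(R)RU\,, \]
and induction on the length gives $(R)=BRU$. Therefore
\[ U=B+BRU=\sum_{m\geq 0}(BR)^mB\,. \]
Choose homogeneous bases of $B$ and $R$. Then $U$ is spanned by the family $\mathcal{U}$ of all products $b_0\rho_1b_1\cdots\rho_mb_m$ of basis elements $b_i\in B$ and $\rho_i\in R$. Define the degree of such a product to be $4m$ plus the sum of the lengths of the $b_i$. The generating series of $\mathcal{U}$ by weight and degree is
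\begin{equation}\label{eq:count}
\sum_{m\geq 0}(\sH_R\sR y^4)^m\,\sH_R=\frac{1}{\sH_R^{-1}-\sR y^4}\,.
\end{equation}
By Theorem \ref{thm:motivic} ii), a member of $\mathcal{U}$ of degree $j$ lowers the depth by $j$.

For each $n\geq 0$ choose a linear form $\pi_n$ on $\mh_{2n}$ with $\pi_n(\zeta^{\mathfrak m}(2)^n)=1$. We claim that the linear forms
\begin{equation}\label{eq:forms}
\xi\longmapsto\pi_n(u\xi)\,,\qquad (n\geq 0,\ u\in\mathcal{U}\text{ of weight }k-2n)
\end{equation}
have no common zero $\xi\neq 0$ in $\mh_k$. Indeed, given $\xi\neq 0$, take $u\in\mathcal{U}$ of maximal weight with $u\xi\neq 0$. Since $\mathcal{U}$ spans $U$, every $\sigma_a$ annihilates $u\xi$. By Theorem \ref{thm:motivic} i), the element $u\xi$ is a nonzero multiple of some $\zeta^{\mathfrak m}(2)^n$, and the claim follows.

On $D_r\mh_k$ the form \eqref{eq:forms} vanishes if $\deg u>r$. It also vanishes if $\deg u=r$ and $n\geq 1$, because $D_0\mh=\mh_0$. So $\dim D_r\mh_k$ is at most the number of the remaining pairs $(n,u)$. By \eqref{eq:count} this number is the coefficient of $x^ky^r$ in the stated series.
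\end{proof}

The presentation of $A=A_R$ gives an exact sequence of right $A$-modules
\begin{equation}\label{eq:res}
R\otimes A\xrightarrow{\ d\ }V\otimes A\longrightarrow A\longrightarrow\Q\longrightarrow 0\,,
\end{equation}
where $d(P\otimes u)=\sum_{a,b}p_{a,b}\,\sigma_a\otimes\sigma_bu$ and the second map is the multiplication. Thus $(1-\sO y+\sR y^2)\sH_R-1$ is the Hilbert series of $\ker d$, and the two conditions in the following standard definition are equivalent (cf.\ \cite{A}).

\begin{definition}\label{def:inert}
We call $R$ \emph{inert} if $\sH_R=(1-\sO y+\sR y^2)^{-1}$, that is, if the map $d$ in \eqref{eq:res} is injective.
\end{definition}

For inert $R$ the denominator in Lemma \ref{lem:bound} is $1-\sO y+\sR y^2-\sR y^4$. Our task is therefore to find large inert subspaces of $W$.

\section{Period polynomials and total positivity}\label{sec:perpol}

For $f\in S_k$ let $L_f^*(s)=\int_0^\infty f(iy)y^{s-1}dy$ be the completed $L$-function. By the Eichler--Shimura isomorphism (see \cite{KZ,GKZ}), the map
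\begin{equation}\label{eq:es}
f\longmapsto\sum_{\substack{a+b=k\\ a,b\geq 3\text{ odd}}}(-1)^{\frac{b-1}{2}}\binom{k-2}{b-1}L_f^*(b)\,X^{a-1}Y^{b-1}
\end{equation}
is an isomorphism from $S_k$ to $W_k\otimes\C$. We need to prescribe coefficients of a period polynomial at positions of our choice. Particular sets of periods were shown to be independent in \cite{F} and \cite{LNX}. The general case follows from the composition formula for totally positive kernels (see \cite{K}).

\begin{lemma}\label{lem:tp}
Let $n=\dim S_k\geq 1$, and let $0<t_1<\dots<t_n$ be real numbers. Then the linear forms $f\mapsto L_f^*(\frac k2+t_i)$ on $S_k$ are linearly independent.
\end{lemma}

\begin{proof}
We can write $k-12n=4\mu+6\nu$ with $\mu\in\{0,1,2\}$ and $\nu\in\{0,1\}$. Put $h=\Delta^nE_4^\mu E_6^\nu$, where $\Delta$ is the discriminant and $E_4,E_6$ are the Eisenstein series with constant term one. If $j$ is the modular invariant, then $h,hj,\dots,hj^{n-1}$ is a basis of $S_k$. For $u>0$ the function $w(u)=h(ie^u)e^{ku/2}$ is positive, and $J(u)=j(ie^u)$ is real and strictly increasing.

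Split the integral defining $L_f^*$ at $y=1$ and use $f(i/y)=(iy)^kf(iy)$. This gives
\[ L^*_{hj^m}\Big(\frac k2+t\Big)=\int_0^\infty J(u)^m K(tu)\,w(u)\,du\,,\qquad K(z)=e^z+(-1)^{\frac k2}e^{-z}\,. \]
By multilinearity, the determinant of these numbers for $0\leq m<n$ and $t=t_1,\dots,t_n$ equals
\begin{equation}\label{eq:det}
\int_{0<u_1<\dots<u_n}\det\big(J(u_l)^m\big)_{l,m}\,\det\big(K(t_iu_l)\big)_{i,l}\,\prod_{l=1}^n w(u_l)\,du_l\,.
\end{equation}
The first determinant is a Vandermonde determinant, and it is positive because $J$ is increasing. For the second, write $K(z)=\sum_{e\geq 0}c_ez^e$. All $c_e$ are nonnegative, and infinitely many are positive. The Cauchy--Binet formula gives
\[ \det\big(K(t_iu_l)\big)_{i,l}=\sum_{e_1<\dots<e_n}c_{e_1}\cdots c_{e_n}\det\big(t_i^{e_m}\big)_{i,m}\det\big(u_l^{e_m}\big)_{l,m}\,. \]
Generalized Vandermonde determinants with increasing positive nodes and increasing exponents are positive. Hence the integrand of \eqref{eq:det} is positive, and the integral is nonzero.
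\end{proof}

\begin{corollary}\label{cor:coeff}
Any $\dim S_k$ or fewer of the linear forms $P\mapsto p_{a,b}$ on $W_k$, where $3\leq a<b$ are odd and $a+b=k$, are linearly independent.
\end{corollary}

\begin{proof}
By \eqref{eq:es}, the form $p_{a,b}$ corresponds to a nonzero multiple of $L_f^*(b)$. Since $b>\frac k2$, Lemma \ref{lem:tp} applies.
\end{proof}

\section{Period polynomial relations in arbitrary depth}\label{sec:proofs}

Fix a set $I$ of odd integers $\geq 3$. The following criterion is a form of Anick's criterion \cite{A}. It is the one used by Labute \cite{La} and Schmidt \cite{Sch} to construct mild pro-$p$ groups.

\begin{lemma}\label{lem:anick}
Let $R\subset W$ be a graded subspace. Suppose that every nonzero $P\in R$ satisfies $p_{a,b}=0$ for all $a,b\in I$, and $p_{a,b}\neq 0$ for some $a\in I$ and $b\notin I$. Then $R$ is inert.
\end{lemma}

\begin{proof}
Choose a total order on the letters in which the $\sigma_a$ with $a\in I$ are larger than all others. Order the words of a given weight and length first by the number of letters from $I$, and then lexicographically. This order is compatible with concatenation.

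By assumption, the largest word in a nonzero element of $R_k$ has the form $\sigma_a\sigma_b$ with $a\in I$ and $b\notin I$. A basis of $R_k$ in echelon form gives $\dim R_k$ different such words, which we call forbidden. The second letter of a forbidden word is never the first letter of a forbidden word, so forbidden words cannot overlap. By the diamond lemma \cite{Be}, the words without a forbidden factor form a basis of $A_R$. Inclusion and exclusion over the sets of forbidden factors of a word, which are pairwise disjoint, now gives
\[ \sH_R=\sum_{m\geq 0}(\sO y-\sR y^2)^m\,. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
If $s_k=0$, put $R_k=0$. Otherwise choose $s_k$ of the $\beta_k$ pairs with exactly one entry in $I$, and add the $\alpha_k$ pairs with both entries in $I$. By \eqref{eq:sk} these are at most $\dim S_k$ pairs. Corollary \ref{cor:coeff} therefore allows us to prescribe the corresponding coefficients of an element of $W_k$ arbitrarily.

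For each of the $s_k$ chosen pairs, take an element of $W_k$ with coefficient $1$ at this pair and coefficient $0$ at the other $\alpha_k+s_k-1$ pairs. Let $R_k$ be the span of these elements. Then $\dim R_k=s_k$. The coefficients $p_{a,a}$ vanish by antisymmetry, so $R=\bigoplus_kR_k$ satisfies the hypothesis of Lemma \ref{lem:anick}. Thus $R$ is inert with $\sR=\sS_I$, and the theorem follows from Lemma \ref{lem:bound}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main1}]
For i) take $I=\{7,19,31,\dots\}$. If $k\not\equiv 2\bmod 12$ is even, then $\alpha_k=0$ and
\[ \beta_k=\#\{a\in I\mid a\leq k-3\}=\Big\lfloor\frac{k+2}{12}\Big\rfloor\geq\dim S_k\,. \]
Hence $s_k=\dim S_k$. If $k=12m+2$ with $m\geq 1$, then $s_k=\beta_k=0$ and $\dim S_k=m-1$. This gives the formula for $\sS_I$.

For ii) put $\delta=1-\sqrt{2/3}$, so that $\delta^2+2\delta(1-\delta)=\frac13$. Let each odd integer $\geq 3$ belong to $I$ independently with probability $\delta$. For even $k$ there are $\frac k4+O(1)$ pairs $a<b$ with $a+b=k$, and they are pairwise disjoint. By Hoeffding's inequality and the Borel--Cantelli lemma we have, with probability one,
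\[ \alpha_k=\delta^2\,\frac k4+o(k)\,,\qquad \beta_k=2\delta(1-\delta)\,\frac k4+o(k)\,. \]
For any such $I$ we get $s_k=(1-3\delta^2)\frac{k}{12}+o(k)$, and $1-3\delta^2=2\sqrt6-4$.
\end{proof}

We now turn to Theorem \ref{thm:main2}. From here on let $A=A_W$. It is the enveloping algebra of the Lie algebra $L=F/(W)$, where $F\subset U$ is the free Lie algebra on $V$. For a left $A$-module $N$ define
\[ d_N:W\otimes N\longrightarrow V\otimes N\,,\qquad P\otimes m\longmapsto\sum_{a,b}p_{a,b}\,\sigma_a\otimes\sigma_bm\,. \]
By Definition \ref{def:inert}, the space $W$ is inert if and only if $d_A$ is injective. Because the relations are Lie elements, it is enough to check injectivity on a single module. The argument is the usual tensor product trick for modules over a Hopf algebra.

\begin{lemma}\label{lem:onemodule}
Let $N=\bigoplus_{i\geq 0}N_i$ be a nonzero $A$-module which is graded by length. If $d_N$ is injective, then $W$ is inert.
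\end{lemma}

\begin{proof}
Let $L$ act on $N\otimes A$ by $\xi(m\otimes u)=\xi m\otimes u+m\otimes\xi u$, and write $A_j$ for the part of $A$ of length $j$. Let $z\neq 0$ be an element of $W\otimes N\otimes A$. Take the smallest $j$ for which its component $z_j\in W\otimes N\otimes A_j$ is nonzero. The component of $d_{N\otimes A}(z)$ in $V\otimes N\otimes A_j$ is $(d_N\otimes 1)(z_j)$, which is nonzero. So $d_{N\otimes A}$ is injective.

Now take a nonzero $m\in N_i$. The map $u\mapsto u(m\otimes 1)$ is a homomorphism of left modules from $A$ to $N\otimes A$. It is injective, since the component of $u(m\otimes 1)$ in $N_i\otimes A$ is $m\otimes u$. Hence $d_A$ is a restriction of $d_{N\otimes A}$, and it is injective as well.
\end{proof}

Let $M_r$ be the $\Q$-span of the monomials $x_1^{a_1-1}\cdots x_r^{a_r-1}$ with odd $a_i\geq 3$. We identify such a monomial with the word $\sigma_{a_1}\cdots\sigma_{a_r}$, so that $M=\bigoplus_{r\geq 0}M_r$ equals $U$ as a vector space. Let $\operatorname{pr}$ be the projection from $\Q[x_1,\dots,x_r]$ to $M_r$ which deletes all other monomials. For $g\in M_{r-1}$ put
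\begin{equation}\label{eq:ihara}
\begin{split}
\sigma_a\circ g=\operatorname{pr}\Big(&x_1^{a-1}g(x_2,\dots,x_r)\\
&+\sum_{i=1}^{r-1}(x_{i+1}-x_i)^{a-1}\big(g(\dots,\widehat{x}_{i+1},\dots)-g(\dots,\widehat{x}_i,\dots)\big)\Big)\,,
\end{split}
\end{equation}
where the hat marks the omitted variable. Without $\operatorname{pr}$ this is the depth-graded Ihara action of \cite{B2}, in which $W$ acts by zero. That action preserves the span of the deleted monomials. Hence \eqref{eq:ihara} makes $M$ an $A$-module.

Define endomorphisms $E$ and $C$ of $M_r=V\otimes M_{r-1}$ by
\[ E(\sigma_a\otimes g)=\sigma_a\circ g\,,\qquad C(\sigma_{a_1}\cdots\sigma_{a_r})=\sigma_{a_1}\circ(\cdots\circ(\sigma_{a_r}\circ 1))\,. \]
For $r\geq 2$ let $T$ be the restriction of $E-1$ to $W\otimes M_{r-2}$. The parts of weight $k$ of these maps are $E_{k,r}$, $C_{k,r}$ and $T_{k,r}$.

\begin{lemma}\label{lem:tasaka}
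We have $T=-d_M$. In particular, $T$ takes values in $\ker E$.
\end{lemma}

\begin{proof}
Let $w\in W\otimes M_{r-2}$. By the second equation in \eqref{eq:per}, the first term of $E(w)$ cancels the term with $i=1$. In the remaining terms we interchange the first two arguments of $w$, which changes the sign. This gives
\begin{align*}
E(w)=-\operatorname{pr}\sum_{i=2}^{r-1}\Big(&w(x_1,x_{i+1}-x_i,x_2,\dots,\widehat{x}_{i+1},\dots,x_r)\\
&-w(x_1,x_{i+1}-x_i,x_2,\dots,\widehat{x}_{i},\dots,x_r)\Big)\,.
\end{align*}
The right-hand side is $w-d_M(w)$. Finally, $Ed_M=0$ because $W$ acts by zero on $M$.
\end{proof}

\begin{lemma}\label{lem:free}
The following statements are equivalent.
\begin{enumerate}[i)]
\item Statement \textup{(S)} holds for all $k$ and $r$.
\item The $A$-module $M$ is free.
\item The map $A\rightarrow M$, $u\mapsto u\circ 1$, is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
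Tensoring \eqref{eq:res} with $M$ and using Lemma \ref{lem:tasaka}, we see that i) means $\Tor_1^A(\Q,M)=0$. For a module graded in nonnegative degrees this is equivalent to ii). If $M$ is free, then $1\in M_0$ is part of a basis, so ii) implies iii).

For the converse we view $M=U$ as the enveloping algebra of $F$. By \eqref{eq:ihara} we have $\sigma_a\circ m=\sigma_am+\partial_a(m)$. Here $\partial_a$ is the derivation of $U$ which sends $g\in V$ to
\[ \operatorname{pr}\big((x_2-x_1)^{a-1}(g(x_1)-g(x_2))\big)\,. \]
This polynomial is antisymmetric, so $\partial_a$ preserves $F$. Consider the operators $m\mapsto cm+\partial(m)$, where $c\in F$ and $\partial$ is a derivation preserving $F$. They are closed under commutators. So every $\xi\in L$ acts by such an operator, with $c=\xi\circ 1$.

A derivation which preserves $F$ also preserves the Poincar\'e--Birkhoff--Witt filtration of $U$. Hence $M$ is a filtered $A$-module, and $\xi\in L$ acts on $\operatorname{gr}M=\Sym(F)$ as multiplication by $\xi\circ 1$. If iii) holds, then $\xi\mapsto\xi\circ 1$ is an injective linear map from $L$ to $F$. Then $\Sym(F)$ is free over $\operatorname{gr}A=\Sym(L)$. Lifting a homogeneous basis shows that $M$ is free over $A$.
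\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
For i) let $N$ be the submodule $\bigoplus_{r\geq r_0}M_r$ of $M$. By the hypothesis and Lemma \ref{lem:tasaka}, the map $d_N$ is injective. Lemma \ref{lem:onemodule} shows that $W$ is inert. Since $\dim W_k=\dim S_k$, Lemma \ref{lem:bound} with $R=W$ gives \eqref{eq:bk}.

For ii) note that the image of $C$ is $A\circ 1$. So (B) says that $A\circ 1$ has the Hilbert series $(1-\sO y+\sS y^2)^{-1}$. Suppose first that (I) holds. Then $W$ is inert, so this series is the Hilbert series of $A$. Thus (B) holds if and only if $A\rightarrow M$ is injective, and by Lemma \ref{lem:free} this is equivalent to (S).

Suppose now that (S) and (B) hold. Then $A\cong A\circ 1$ by Lemma \ref{lem:free}, and (B) shows that $W$ is inert. So $d_A$ is injective. Since $M$ is free, $d_M$ is injective too, and this is (I).
\end{proof}

We close with an example and two remarks.

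\begin{ex}
Take $I=\{7,19,31,\dots\}$. The space $R_{12}=W_{12}$ is spanned by
\[ \rho=[\sigma_3,\sigma_9]-3[\sigma_5,\sigma_7]\,, \]
and its forbidden word is $\sigma_7\sigma_5$. Let $B$ be the span of the words without a forbidden factor. In weight $12$ the family $\mathcal{U}$ consists of $\sigma_3\sigma_9$, $\sigma_9\sigma_3$ and $\sigma_5\sigma_7$ in degree two, and of $\sigma_3^4$ and $\rho$ in degree four. Together with the pair $(n,u)=(6,1)$ this gives $\dim D_2\mz_{12}\leq 4$. The pairs with $n\geq 1$ and $\deg u=1$ do not occur, because the weight is even. Without $\rho$ the bound would be $5$, and the difference is the relation \eqref{eq:gkz}.
\end{ex}

\begin{remark}
The map $C$ factors through $A_R$ for every $R\subset W$. So the proof of Theorem \ref{thm:main1} also gives the unconditional bound
\[ 1+\sum_{k,r\geq 1}\rank C_{k,r}\,x^ky^r\leq\frac{1}{1-\sO y+\sS_Iy^2}\,. \]
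For $r\leq 4$ the bound with $\sS$ in place of $\sS_I$ is known by \cite{T} and \cite{DMNW}.
\end{remark}

\begin{remark}
If $W$ is inert, then \eqref{eq:res} is a linear free resolution of $\Q$ of length two. Under the hypothesis of Theorem \ref{thm:main2} i), the algebra $A$ is therefore Koszul of global dimension two. This is the condition studied in \cite{EL}. It remains open, as does the bound \eqref{eq:bk} itself.
\end{remark}

\end{document}
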